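\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
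\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\title{Affine Artin groups are residually finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a faithful representation of Lawrence--Krammer type for every Artin group of affine type. It is given by explicit finite matrices over the group ring of $\Z\times F_2$. It follows that every affine Artin group is residually finite, is virtually residually torsion-free nilpotent, and is linear over a division ring.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Previous results}
Bigelow \cite{Big} and Krammer \cite{Kra} proved that the Lawrence--Krammer representation of the braid group is faithful. Cohen--Wales \cite{CW} and Digne \cite{Dig} extended this to show that all Artin groups of spherical type are linear, hence residually finite. Marin \cite{Mar} deduced that their pure subgroups are residually torsion-free nilpotent. Cohen, Gijsbers and Wales \cite{CGW} placed these representations inside BMW algebras of simply laced type, and generalized them by allowing non-commutative coefficients.

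Beyond spherical type, the method has reached only the Artin \emph{monoid}. Paris \cite{Par} constructed infinite-dimensional representations that are faithful on the monoid, and Castella \cite{Cas} classified such representations in affine type. The obstacle is that there is no Garside element with which to make a given group element positive.

For affine Artin groups, McCammond and Sulway \cite{MS} solved the word problem, and Paolini and Salvetti \cite{PS} proved the $K(\pi,1)$ conjecture. A proof of that conjecture for all Artin groups was announced in \cite{OAI}. Much less is known about finite quotients. The groups of types $\wt A_n$ and $\wt C_n$ embed in braid groups (see \cite{All}), so they are linear. Type $\wt G_2$ is residually finite by a splitting due to Squier \cite{Squ} (see \cite{Jan}). In October 2026, Hughes, Ng, Ragosta, Scherich and Verberne \cite{HNRSV} wrote: ``It appears to be unknown if every affine Artin group is linear or even residually finite.''

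\subsection*{New results}
Let
\[
R=\Z[q^{\pm1}]\ang{z^{\pm1},X^{\pm1}}
\]
be the integral group ring of $\Z\times F_2$. Here $q$ is central, and $z,X$ generate the free group $F_2$. Let $G$ be an irreducible Artin group of affine type. The first two theorems pass at once to direct products.

\begin{mainthm}\label{A}
The group $G$ embeds in $\GL_D(R)$ for some finite $D$. In particular, $G$ is linear over a division ring.
\end{mainthm}

The matrices are given in \eqref{eq:S} and \eqref{eq:rho}. In type $\wt E_8$ they have size $D=285$.

\begin{mainthm}\label{B}
The group $G$ is residually finite. More precisely, let $G_1\le G$ be the preimage of the translation subgroup of the affine Weyl group. This finite-index subgroup is residually torsion-free nilpotent. Hence it is bi-orderable, and residually a finite $p$-group for every prime $p$.
\end{mainthm}

Both theorems come from an exact formula for a pole order. Let $G^+$ be the monoid of positive elements. Let $\cS\subset G^+$ be the set of simple elements, that is, positive lifts of reduced words. Put
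\[
\cP_0=G^+,\qquad \cP_k=\cP_{k-1}\,\cS^{-1}\,G^+\quad(k\ge1).
\]
These sets increase and exhaust $G$. In Section~\ref{sec:lead} we specialize the representation to operators $\rho[g]$ that are Laurent polynomials in a variable $x$. We leave aside type $\wt A_1$, where $G=F_2$ and Theorems \ref{A} and \ref{B} are classical.

\begin{mainthm}\label{C}
For $g\in G$ and $k\ge0$, the operator $x^k\rho[g]$ is polynomial in $x$ if and only if $g\in\cP_k$.
\end{mainthm}

We do not prove linearity over a commutative field. That part of the question in \cite{HNRSV} remains open.

\subsection*{Method and sources}
Our generators are rank-one perturbations of operators $S_i$, as in \cite{CGW,Par}. The $S_i$ are modelled on Lusztig's braid group action \cite{Lus} on the zero weight space of the square of the adjoint representation, but we verify all relations directly. Unlike the Lawrence--Krammer module, our module also has basis vectors for imaginary roots.

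Following Krammer \cite{Kra} and H\'ee \cite{Hee}, we show that leading coefficients are nonnegative, so that nothing cancels (Section~\ref{sec:lead}). Their supports are controlled by subalgebras of a loop algebra (Section~\ref{sec:lie}). The missing Garside element is replaced by a rewriting statement, Proposition~\ref{prop:chain}, for Dyer's biclosed sets of roots \cite{Dye} and the associated Mikado braids (see \cite{DG}). Lemmas \ref{lem:class} and \ref{lem:pol}(b) are versions of the classification and the lattice property of affine biclosed sets, due to Dyer and Barkley--Speyer \cite{BS1,BS2}. We prove the forms that we need.

\section{Notation}\label{sec:not}

Let $\Phi_0$ be a root system of type $A_n$ ($n\ge2$), $D_n$ or $E_n$, viewed as linear functions on a Euclidean space $E$, with $(\al,\al)=2$. Let $\delta$ be the constant function $1$. A \emph{root} is an element of $\Phi=\Phi_0+\Z\delta$. The form extends with $\delta$ in its radical. For roots $\be,\be'$, the sum $\be+\be'$ is a root exactly when $(\be,\be')=-1$, and lies in $\Z\delta$ exactly when $(\be,\be')=-2$.

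The zero sets of roots are the \emph{walls}. They cut $E$ into \emph{alcoves}. Write $\Phi^\pm(c)$ for the roots that are positive, respectively negative, on the alcove $c$. The \emph{root of a wall at $c$} is the element of $\Phi^+(c)$ that vanishes on it. Let $\Sep(c,d)$ be the set of walls separating $c$ from $d$. An alcove is \emph{between} $c$ and $d$ if it lies on a minimal gallery from $c$ to $d$. The \emph{first walls} of $(c,d)$ are the walls of $c$ in $\Sep(c,d)$, and the \emph{last walls} are the walls of $d$ in $\Sep(c,d)$.

Fix the fundamental alcove $c_*$, with simple roots $\al_0,\dots,\al_n$. Let $W$ be the affine Weyl group and $A$ its Artin group, with generators $\sigma_i$. A \emph{signed gallery} is a gallery with a sign on each step. It spells an element of $A$, a step of type $i$ contributing $\sigma_i^{\pm1}$.

We treat the other affine types at the same time by folding. Let $\tau$ be a diagram automorphism of $\Phi_0$, acting linearly on $E$, chosen as follows.
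\[
\begin{array}{c|ccccc}
G&\wt A_n,\wt D_n,\wt E_n&\wt B_n\ (n\ge3)&\wt C_n\ (n\ge2)&\wt F_4&\wt G_2\\ \hline
\Phi_0&A_n,D_n,E_n&D_{n+1}&A_{2n-1}&E_6&D_4\\
\text{order of }\tau&1&2&2&2&3
\end{array}
\]
From now on $n$ is the rank of $\Phi_0$. Call an object \emph{symmetric} if it is $\tau$-stable.

We use the following standard facts \cite{Ste,Cri}. Each $\tau$-orbit $J$ of nodes consists of pairwise non-adjacent nodes. The traces of the walls on $E^\tau$ form the reflection arrangement of the Coxeter group $W^\tau$ of $G$. Each trace comes from one $\tau$-orbit of mutually orthogonal walls. The alcoves of this arrangement are the traces of the symmetric alcoves. The group $G$ has one generator $\sigma_J$ for each orbit $J$, and $\sigma_J\mapsto\prod_{i\in J}\sigma_i$ defines a homomorphism $G\to A$. We do not assume that it is injective. Signed galleries in $E^\tau$ spell elements of $G$.

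\section{The representation}\label{sec:rep}

Put $\ep=1-q^2$, $\mu=q^2\ep$ and $\nu=\ep(1-q^4)$. Then $\mu^2+\ep\nu=\ep^2$.

Let $B$ be the free $\Z[q^{\pm1}]$-module on $h_0,\dots,h_n$, with symmetric form $\ang{h_i,h_i}=q+q^{-1}$ and $\ang{h_i,h_j}=(\al_i,\al_j)$ for $i\ne j$. The Burau operators
\[
T_ih=h-q\ang{h_i,h}h_i
\]
are invertible and self-adjoint, and satisfy the braid relations. They also act on $Q=\Sym^2B$. Put $p_i=h_i^2\in Q$, and define a linear form on $Q$ by $p_i^*(hh')=\ang{h_i,h}\ang{h_i,h'}$. Let
\[
V=\bigoplus_{\be\in\Phi}\Z[q^{\pm1}]\,e_\be\ \oplus\ \bigoplus_{m\in\Z}z^mQ,\qquad ze_\be=e_{\be+\delta}.
\]
This is a free module of rank $D=|\Phi_0|+\binom{n+2}{2}$ over $R_0=\Z[q^{\pm1},z^{\pm1}]$. Define $R_0$-linear maps $S_i$ by
\begin{equation}\label{eq:S}
\begin{aligned}
S_ie_\be&=\begin{cases}
e_\be&\text{if }(\be,\al_i)=0,\\
qe_{\be-\al_i}&\text{if }(\be,\al_i)=1,\\
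qe_{\be+\al_i}+\ep e_\be&\text{if }(\be,\al_i)=-1,
\end{cases}\\
S_ie_{\al_i}&=q^2e_{-\al_i},\\
S_i\omega&=T_i\omega+\mu\,p_i^*(\omega)\,e_{-\al_i}\qquad(\omega\in Q),\\
S_ie_{-\al_i}&=q^2e_{\al_i}+\mu p_i+\nu e_{-\al_i}.
\end{aligned}
\end{equation}
The formulas show that $S_i$ is surjective, hence invertible.

\begin{lemma}
The $S_i$ satisfy the braid relations of $A$.
\end{lemma}

\begin{proof}
Let $i,j$ be non-adjacent. Then $S_i$ fixes $e_{\pm\al_j}$ and $p_j$, so $S_i$ and $S_j$ commute on $e_{\pm\al_j}$, and likewise on $e_{\pm\al_i}$. For $\omega\in Q$, the vector
\[
S_iS_j\omega=T_iT_j\omega+\mu p_i^*(\omega)e_{-\al_i}+\mu p_j^*(\omega)e_{-\al_j}
\]
is symmetric in $i$ and $j$. On the remaining $e_\be$ the maps commute, because adding $\pm\al_i$ to $\be$ does not change $(\be,\al_j)$.

Now call two adjacent nodes $1$ and $2$. Write $e_1,e_2,e_{12}$ for the basis vectors of $\al_1,\al_2,\al_1+\al_2$, and $f_1,f_2,f_{12}$ for those of their negatives. A root that is not congruent to one of these six modulo $\delta$ has an orbit of size $1$ or $3$ under the two reflections. On the span of such an orbit, $S_1$ and $S_2$ act trivially or as the unreduced Burau matrices
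$\left(\begin{smallmatrix}\ep&q\\q&0\end{smallmatrix}\right)\oplus1$ and $1\oplus\left(\begin{smallmatrix}\ep&q\\q&0\end{smallmatrix}\right)$.

For the other vectors, note that
\[
r=T_1p_2+\ep p_1=p_1+p_2+2qh_1h_2\qquad\text{and}\qquad r^*=p_2^*T_1+\ep p_1^*
\]
are symmetric in $1$ and $2$. Also $T_1T_2p_1=q^2p_2$, $p_1^*T_2T_1=q^2p_2^*$, $p_1^*(p_2)=1$ and $p_1^*(T_2p_1)=q^{-2}$. With $\Delta=S_1S_2S_1$, the formulas \eqref{eq:S} give
\begin{align*}
\Delta e_{12}&=q^4f_{12},\qquad \Delta e_1=q^4f_2+q^3\ep f_{12},\qquad \Delta e_2=q^4f_1+q^3\ep f_{12},\\
\Delta\omega&=T_1T_2T_1\omega+q^2\mu\bigl(p_2^*(\omega)f_1+p_1^*(\omega)f_2\bigr)+q\mu\,r^*(\omega)f_{12},\\
\Delta f_1&=q^4e_2+q^2\mu p_2+q^2\ep f_1+q^2\nu f_2+q\ep^2f_{12},\\
\Delta f_2&=q^4e_1+q^2\mu p_1+q^2\ep f_2+q^2\nu f_1+q\ep^2f_{12},\\
\Delta f_{12}&=q^4e_{12}+q^3\ep(e_1+e_2)+q\mu r+q\ep^2(f_1+f_2)+(q^2\nu+\ep^3)f_{12}.
\end{align*}
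This table is unchanged when $1$ and $2$ are exchanged. So $S_1S_2S_1=S_2S_1S_2$.
\end{proof}

Let $g_i\colon V\to R_0$ be the $R_0$-coordinate of $e_{-\al_i}$, and put
\[
v_i=e_{\al_i}-q^2p_i+q^4e_{-\al_i}.
\]
From \eqref{eq:S} we get $S_iv_i=q^6v_i$, $g_iv_i=q^4$, and $g_iv_j=0$ for $i\ne j$. For non-adjacent $i\neq j$ we get $S_jv_i=v_i$ and $g_iS_j=g_i$. For adjacent nodes $1,2$, let $g_{12}$ be the coordinate of $f_{12}$. Then
\begin{equation}\label{eq:vg}
\begin{gathered}
S_1S_2v_1=q^2v_2,\qquad S_1v_2+\ep v_1=qe_{12}+\ep(e_1+e_2)-q^2r+q^5f_{12},\\
g_1S_2=qg_{12}=g_2S_1,\qquad g_{12}S_1=qg_2+\ep g_{12},\qquad g_{12}v_1=g_{12}v_2=0.
\end{gathered}
\end{equation}
Choose an $R_0$-basis of $V$. Then $S_i$ is a matrix, $v_i$ is a column and $g_i$ is a row, all over $R_0\subset R$. Define
\begin{equation}\label{eq:rho}
\rho_i=S_i+q^2\,v_i\,(X-1)\,g_i\ \in M_D(R).
\end{equation}

\begin{prop}
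The map $\sigma_i\mapsto\rho_i$ defines a homomorphism $\rho\colon A\to\GL_D(R)$.
\end{prop}

\begin{proof}
We have $\rho_i=S_i\bigl(1+q^{-4}v_i(X-1)g_i\bigr)$. The second factor has inverse $1+q^{-4}v_i(X^{-1}-1)g_i$. For non-adjacent nodes, the identities above show that $\rho_i$ and $\rho_j$ commute.

For adjacent nodes put $Y=q^2(X-1)$. In $\rho_1\rho_2\rho_1$, every term with two or more factors $Y$ vanishes, because $g_1v_2=g_2v_1=g_1S_2v_1=0$. By \eqref{eq:vg}, the terms with one factor $Y$ add up to
\[
q^2(v_1Yg_2+v_2Yg_1)+q(S_1v_2+\ep v_1)Yg_{12}.
\]
This is symmetric in $1$ and $2$.
\end{proof}

\section{Leading terms}\label{sec:lead}

\subsection{A specialization}
In Sections \ref{sec:lead}--\ref{sec:proof}, $q$ is a transcendental real number with $0<q<1$. Thus $\ep,\mu,\nu>0$. Let $\K=\R(\Lambda)$, ordered so that $\Lambda$ exceeds every real number. We now write $V$ for $V\otimes_{\Z[q^{\pm1}]}\K$, and $e_\be^*$ for the $\K$-coordinate of $e_\be$.

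Let $R$ act on $\K[x^{\pm1}][z^{\pm1}]$ as follows. The element $z$ acts by multiplication, and
\[
Xf=f+(x-1)\lambda(f)\cdot1,
\]
where $\lambda$ is the $\K[x^{\pm1}]$-linear form with $\lambda(z^m)=\Lambda^m$ for $m\ge0$ and $\lambda(z^m)=0$ for $m<0$. This operator is invertible because $\lambda(1)=1$. Then $\rho_i$ acts on $V[x^{\pm1}]$ by
\[
\rho_i=S_i+q^2(x-1)v_i\lambda_i,\qquad \lambda_i=\sum_{m\ge0}\Lambda^me^*_{m\delta-\al_i}.
\]
For a word or signed gallery, let $\rho[\,\cdot\,]$ be the product of the corresponding operators $\rho_i^{\pm1}$, \emph{with the first letter acting first}. Reversal of words is an anti-automorphism of any Artin group. So $\rho[g]$ is well defined for $g$ in $A$ or in $G$.

Let $V_+$ be spanned by the $e_\be$ with $\be\in\Phi^+(c_*)$ and the $z^mQ$ with $m\ge1$. Let $\pr\colon V\to V_+$ be the coordinate projection, and put $\ph_i=\pr S_i|_{V_+}$. By \eqref{eq:S},
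\begin{equation}\label{eq:pr}
\pr S_i=\ph_i\pr+q^2e_{\al_i}e^*_{-\al_i},\qquad
\ker\ph_i=\K e_{\al_i},\qquad \operatorname{im}\ph_i=V_+\cap\ker e^*_{\al_i}.
\end{equation}
The operator $\zeta=\pr z^{-1}$ is locally nilpotent on $V_+$. So $U=\sum_{m\ge0}\Lambda^m\zeta^m$ is an automorphism of $V_+$. Define the surjection
\[
\pi=U\pr=\sum_{m\ge0}\Lambda^m\pr z^{-m}\colon V\to V_+.
\]
We have $\pi v_i=e_{\al_i}$. Since $S_i$ commutes with $z$, \eqref{eq:pr} gives $\pi S_i=\ph_i\pi+q^2e_{\al_i}\lambda_i$. In particular $e^*_{\al_i}\pi S_i=q^2\lambda_i$. Therefore
\begin{equation}\label{eq:lead}
\pi\rho_i=\ph_i\pi+q^2x\,e_{\al_i}\lambda_i,\qquad
\rho_i^{-1}=S_i^{-1}+q^{-6}(x^{-1}-1)\,v_i\,e^*_{\al_i}\pi .
\end{equation}

Let $\cK\subset V_+$ be the cone of nonnegative combinations of the vectors $e_\be$ and $z^mh^2$, where $h\in B\otimes\K$. It spans $V_+$, and $\ph_i\cK\subset\cK$.

\subsection{Positive galleries}
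For an alcove $c=wc_*$, let $V_c$ be a copy of $V_+$ in which $e_\be$ is renamed $e_H$, where $H$ is the wall of $w\be$. A step of type $i$ from $c$ to $c'$ gives the map $\ph(c,c')=\ph_i\colon V_c\to V_{c'}$.

Suppose that this step crosses the wall $K$, with root $\al$ at $c$ and reflection $s_K$. Let $H\ne K$ have root $\be$ at $c$. Then $\ph(c,c')$ kills $e_K$, and
\begin{equation}\label{eq:step}
\begin{aligned}
e_H&\longmapsto\begin{cases}
q^{(\be,\al)}e_H&\text{if }(\be,\al)\ge0,\\
qe_H+\ep e_{s_KH}&\text{if }(\be,\al)=-1,\\
q^2e_H+\mu z^mp_i+\nu e_{s_KH}&\text{if }\be=m\delta-\al,
\end{cases}\\
z^m\omega&\longmapsto z^mT_i\omega+\mu\,p_i^*(\omega)\,e_{\{m\delta+\al=0\}}.
\end{aligned}
\end{equation}
For arbitrary alcoves, let $\ph(c,d)\colon V_c\to V_d$ be the composite along a minimal gallery. It does not depend on the gallery, by \eqref{eq:lead}. For a finite set $F$ of walls, write $\ang F$ for the span of the $e_H$ with $H\in F$, and $\ang F^*$ for the span of the $e_H^*$.

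\begin{lemma}\label{lem:local}
Let $c'$ be between $c$ and $d$.
\begin{enumerate}
\item[(a)] The map $\ph(c,c')$ sends $\ang{\Sep(c,d)}$ onto $\ang{\Sep(c',d)}$, and the first space is the full preimage of the second. In particular, $\ker\ph(c,d)=\ang{\Sep(c,d)}$.
\item[(b)] The map $f\mapsto f\ph(c',d)$ sends $\ang{\Sep(c,d)}^*$ onto $\ang{\Sep(c,c')}^*$. In particular, $e_H^*\ph(c,d)=0$ for $H\in\Sep(c,d)$.
\item[(c)] Let $H\notin\Sep(c,d)$. Then $e_H^*\ph(c,d)e_H>0$. If $H$ is a wall of $d$, then $\ph(c,d)e_H$ is a multiple of $e_H$. If $H$ is a wall of $c$, then $e_H^*\ph(c,d)$ is a multiple of $e_H^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By induction we may assume that $c$ and $c'$ are adjacent across a wall $K$, with root $\al$ at $c$. Let $H\in F=\Sep(c',d)$ have root $\be$ at $c$. Both roots are positive on $c$ and negative on $d$. Hence $(\be,\al)\ne-2$, and if $(\be,\al)=-1$ then the wall $s_KH$ of $\be+\al$ lies in $F$. So $\ph(c,c')$ maps $\ang F$ into itself. Its kernel is $\K e_K$, so it is bijective on $\ang F$. This gives (a).

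(b) Assume that $c'$ and $d$ are adjacent across $K$, and put $F=\Sep(c,c')$. Let $H\in F$, and let $\al,\be$ be the roots of $K,H$ at $d$. Both are negative on $c$, so $(\be,\al)\ne-2$. By \eqref{eq:step}, $e_H^*\ph(c',d)$ involves only $e_H^*$ and, if $(\be,\al)=-1$, also $e^*_{s_KH}$. In that case $s_KH\in F$. The kernel of $f\mapsto f\ph(c',d)$ is $\K e_K^*$, and we conclude as before.

(c) The inequality follows from \eqref{eq:step}, since every step preserves $\cK$. For the other two claims, apply (a) to the alcoves $c,d,s_Hd$, and (b) to $s_Hc,c,d$.
\end{proof}

\subsection{Negative galleries}

\begin{lemma}\label{lem:N}
Let $\gamma$ be a minimal gallery from $c$ to $d$ with all signs negative. Then $x\rho[\gamma]$ is polynomial in $x$, and
\[
\pi\,x\rho[\gamma]\equiv N(c,d)\,\pi\pmod x
\]
for a unique map $N(c,d)\colon V_c\to V_d$, which does not depend on $\gamma$. We have $N(c,d)=UN^0(c,d)$, where $N^0(c,d)$ has real entries. The nonzero entries of both matrices have indices in $\Sep(c,d)\times\Sep(c,d)$. Their $(H',H)$ entries vanish if some minimal gallery from $c$ to $d$ crosses $H'$ before $H$. Finally, $N^0(c,d)_{H,H}>0$ for $H\in\Sep(c,d)$.
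\end{lemma}

\begin{proof}
Let $\gamma$ visit $c=c_0,\dots,c_\ell=d$, crossing walls $K_1,\dots,K_\ell$ of types $i_1,\dots,i_\ell$. Two facts follow from \eqref{eq:pr}.
\begin{enumerate}
\item[(i)] If $\theta\in V$ and $e^*_{\al_i}\theta=0$, then $\ph_i\pr S_i^{-1}\theta=\pr\theta$.
\item[(ii)] If $f\in V_+^*$ and $fe_{\al_i}=0$, then $f\ph_i\pr S_i^{-1}=f\pr$.
\end{enumerate}

For $j\ge l$ put $\theta_{l,j}=S_{i_j}^{-1}\cdots S_{i_{l+1}}^{-1}v_{i_l}$, and view $\pr\theta_{l,j}$ in $V_{c_j}$. We claim that
\[
\ph(c_j,c_l)\pr\theta_{l,j}=e_{K_l},\qquad \pr\theta_{l,j}\in\ang{K_l,\dots,K_j}.
\]
The first statement implies the second by Lemma~\ref{lem:local}(a). The two together imply the first for $j+1$, by (i). So the claim follows by induction. By Lemma~\ref{lem:local}(a),(c), the $K_l$-coordinate of $\pr\theta_{l,j}$ is positive.

The operator $\zeta$ replaces a wall by the next parallel wall towards the current alcove, or by $0$ if there is none. If the first wall has been crossed by $\gamma$, the second has been crossed later. Hence $\pi\theta_{l,j}\in\ang{K_l,\dots,K_j}$ as well. By \eqref{eq:lead}, $\rho_{i_{j+1}}^{-1}\theta_{l,j}=\theta_{l,j+1}$.

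Dually, apply Lemma~\ref{lem:local}(b) and (ii) to each step from $c_{l-1}$ back to $c_0$. At each step, choose the preimage that vanishes on the basis vector of the wall being crossed. This gives
\[
e^*_{\al_{i_l}}S_{i_{l-1}}^{-1}\cdots S_{i_1}^{-1}=f_l\pr,\qquad
f_l\in\ang{K_1,\dots,K_l}^*,\qquad f_l\,\ph(c_{l-1},c)=e^*_{K_l}.
\]
By Lemma~\ref{lem:local}(b),(c), $f_le_{K_l}>0$. Since the $S_i$ commute with $z$, we also have $e^*_{\al_{i_l}}\pi S_{i_{l-1}}^{-1}\cdots S_{i_1}^{-1}=f_l\pi$.

Now expand $\rho[\gamma]$ by \eqref{eq:lead}, grouping the terms by the first step at which the rank-one part is used:
\[
\rho[\gamma]=S_{i_\ell}^{-1}\cdots S_{i_1}^{-1}+q^{-6}(x^{-1}-1)\sum_{l=1}^{\ell}\theta_{l,\ell}\,f_l\,\pi .
\]
So we may take $N^0(c,d)=q^{-6}\sum_l(\pr\theta_{l,\ell})f_l$. Uniqueness holds because $\pi$ is onto. All choices of $\gamma$ spell the same element of $A$, so the triangularity holds for each of them.
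\end{proof}

Suppose that $c^+,c,d,d^-$ lie in this order on a minimal gallery. Cancelling inverse steps gives
\begin{equation}\label{eq:ext}
N(c,d)=\ph(d^-,d)\,N(c^+,d^-)\,\ph(c,c^+).
\end{equation}

\begin{lemma}\label{lem:pos}
All entries of $N(c,d)$ are nonnegative. Hence $N(c,d)\cK\subset\cK$.
\end{lemma}

\begin{proof}
Let $F=\Sep(c,d)$. For each pair of non-parallel walls in $F$, choose an alcove in each of the four quadrants they bound. Choose points $a\in c$ and $b\in d$ with $\al(b-a)\ne0$ for all $\al\in\Phi_0$. For large generic $t$, let $c^+$ contain $a-t(b-a)$ and let $d^-$ contain $b+t(b-a)$. Then \eqref{eq:ext} applies, and all the chosen alcoves are between $c^+$ and $d^-$.

Consider an entry $N(c^+,d^-)_{H',H}$ that contributes to \eqref{eq:ext}. By Lemma~\ref{lem:local}, $H\in\Sep(c,d^-)$ and $H'\in\Sep(c^+,d)$. By triangularity, both walls lie in $F$. If they were not parallel, a minimal gallery through one of the chosen alcoves would cross $H'$ before $H$. So they are parallel, and $H'$ is the $m$-th parallel wall after $H$ for some $m\ge0$.

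Since $N=UN^0$, the entry is a polynomial in $\Lambda$ of degree $m$ with leading coefficient $N^0(c^+,d^-)_{H,H}>0$. It is therefore positive in $\K$. The other two factors in \eqref{eq:ext} preserve $\cK$.
\end{proof}

\begin{lemma}\label{lem:last}
For every last wall $K$ of $(c,d)$ there is a first wall $H$ with $N(c,d)_{K,H}>0$.
\end{lemma}

\begin{proof}
Suppose that $(c,d)$ has another last wall. The square or hexagon of alcoves determined by the two walls then contains an alcove $d'\ne d$, between $c$ and $d$, such that $K$ is a last wall of $(c,d')$. By \eqref{eq:ext} and Lemma~\ref{lem:local}(c), the $K$-rows of $N(c,d)$ and $N(c,d')$ differ by a positive factor. First walls of $(c,d')$ are first walls of $(c,d)$. So we may assume that $K$ is the only last wall.

Under this assumption we prove $N(c,d)_{K,H}>0$ for \emph{every} first wall $H$, by induction on $|\Sep(c,d)|$. The case $H=K$ follows from Lemma~\ref{lem:N}. Otherwise put $c'=s_Hc$, and let $H_2$ be a first wall of $(c',d)$. Then $H_3=s_HH_2$ is a wall of $c$.

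Suppose that $H_3\in\Sep(c,d)$. The square or hexagon at $c$ determined by $H$ and $H_3$ contains an alcove $c''\ne c$, between $c$ and $d$, such that $H$ is a first wall of $(c'',d)$. By \eqref{eq:ext} and Lemma~\ref{lem:local}(c), the $H$-columns of $N(c,d)$ and $N(c'',d)$ differ by a positive factor. Induction applies.

Suppose that $H_3\notin\Sep(c,d)$. Then $H_3\ne H_2$, so the roots of $H$ and $H_3$ at $c$ have inner product $-1$, and their sum is the root of $H_2$. Put $c''=s_{H_3}c$. By \eqref{eq:ext} and \eqref{eq:step},
\begin{gather*}
N(c,d)e_H=N(c'',d)(qe_H+\ep e_{H_2}),\qquad N(c,d)e_{H_2}=qN(c'',d)e_{H_2},\\
N(c',d)e_{H_2}=N(c,d)(qe_{H_2}+\ep e_{H_3})=qN(c,d)e_{H_2}.
\end{gather*}
Lemma~\ref{lem:pos} and induction give $N(c,d)_{K,H}\ge\ep q^{-2}N(c',d)_{K,H_2}>0$.
\end{proof}

\section{Rewriting in the Artin group}\label{sec:chain}

This section does not use the representation. Alcoves of $\Phi$ are assumed symmetric, and galleries are taken in $E^\tau$.

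\subsection{Orientations}
An \emph{orientation} is a set $O\subset\Phi$ with three properties.
\begin{enumerate}
\item[(O1)] $\Phi=O\sqcup(-O)$.
\item[(O2)] If $\be,\be'\in O$ and $\be+\be'\in\Phi$, then $\be+\be'\in O$.
\item[(O3)] For $\al\in\Phi_0$, the set $Z_\al=\{m\in\Z:\al+m\delta\in O\}$ is empty, all of $\Z$, or a half-line.
\end{enumerate}
Let $\Psi^+(O)$ be the set of $\al$ for which $Z_\al$ is a half-line bounded above. Let $\Psi^-(O)$ be the set of $\al$ for which it is a half-line bounded below. Both sets are stable under $\al\mapsto-\al$. For a subsystem $\Psi\subset\Phi_0$ write $\wt\Psi=\Psi+\Z\delta$.

We use the following observation. Let $\mathsf a$ be an alcove of the arrangement of $\wt\Psi$.
\begin{enumerate}
\item[$(*)$] If $O$ contains the negatives of the simple roots of $\mathsf a$, then it contains every root of $\wt\Psi$ that is negative on $\mathsf a$.
\end{enumerate}
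For a component of $\Psi$ of rank one, this follows from (O1) and (O3). In higher rank it follows from (O2), because each non-simple positive root $\be$ is a sum of two positive roots. Indeed, take a simple root $\al$ with $(\be,\al)>0$. Either $\be-\al$ is a root, or $\be=\al+m\delta=(\al+\al')+(m\delta-\al')$, where $\al'$ is a simple root adjacent to $\al$.

\begin{lemma}\label{lem:class}
Let $O$ be a symmetric orientation, and write $\Psi^\pm=\Psi^\pm(O)$. Then $\Psi^+\perp\Psi^-$. There are $\xi,a\in E^\tau$, with $a$ on no wall, such that $\Psi^+\cup\Psi^-=\{\al:\al(\xi)=0\}$, and a root $\be=\al+m\delta$ lies in $O$ exactly when
\[
\al(\xi)<0,\qquad\text{or}\quad \al\in\Psi^+\text{ and }\be(a)<0,\qquad\text{or}\quad \al\in\Psi^-\text{ and }\be(a)>0 .
\]
Conversely, any symmetric data of this form define a symmetric orientation.
\end{lemma}

\begin{proof}
The set $\{\al:Z_\al\ne\emptyset\}$ is closed under sums that are roots, and it contains $\al$ or $-\al$ for each $\al$. So it is a parabolic set, and equals $\{\al:\al(\xi)\le0\}$ for some $\xi$ \cite[VI.1.7]{Bou}. Averaging, we may take $\xi\in E^\tau$. By (O1), $Z_\al=\Z$ when $\al(\xi)<0$, and $Z_\al$ is a half-line when $\al(\xi)=0$.

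Suppose that $\al\in\Psi^+$ and $\al'\in\Psi^-$ are not orthogonal. We may assume $(\al,\al')=-1$. Then (O2) gives $Z_{\al+\al'}=Z_{-\al-\al'}=\Z$, which contradicts (O1).

For any alcove $\mathsf a$ of $\wt\Psi^+$, only finitely many roots of $O\cap\wt\Psi^+$ are positive on $\mathsf a$. If there is one, then by $(*)$ there is a simple one, and crossing its wall lowers their number. So there is an alcove $\mathsf a$ with none. Apply the same argument to $-O$ and $\Psi^-$. Since $\Psi^+\perp\Psi^-$, the two alcoves meet in a nonempty open convex set. This set is symmetric, so it contains a generic point $a$ of $E^\tau$.

The converse is a direct check of (O1)--(O3).
\end{proof}

A signed gallery \emph{follows} $O$ at a step if the sign is positive exactly when the step goes from $\be>0$ to $\be<0$, where $\be$ is the root in $O$ of a wall being crossed.

Let $\cM$ be the complement of the complexified walls in $E^\tau\otimes\C$. A signed gallery gives a path in $\cM$: a positive step from $\be>0$ to $\be<0$ passes the wall with $\operatorname{Im}\be>0$, and a negative step is the inverse of a positive one. Galleries with homotopic paths spell the same element of $G$ \cite{vdL,Sal}.

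We use the following fact about an open set in a vector space. A linear projection from it onto its image is a homotopy equivalence if its fibres are convex. To see this, build a section with a partition of unity and contract the fibres linearly.

Galleries that follow a symmetric orientation $O$ stay in the open set
\[
\Omega_O=\{y\in E^\tau\otimes\C:\ \be(y)\notin-\mathrm i\,\R_{\ge0}\text{ for all }\be\in O\}\subset\cM .
\]
The map $\operatorname{Re}\colon\Omega_O\to E^\tau$ has convex fibres. They are nonempty, because the roots of $O$ that vanish at a point of $E^\tau$ form a symmetric positive system of a finite root system. So $\Omega_O$ is contractible. Hence all galleries from $c$ to $d$ that follow $O$ spell the same element
\[
[c,d]_O\in G,\qquad\text{and}\qquad [c,d]_O[d,d']_O=[c,d']_O .
\]
Write $c\preceq_Od$ if $\Phi^+(c)\cap\Phi^-(d)\subset O$. In that case $[c,d]_O\in\cS$.

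\subsection{A commutation lemma}
Let $C$ be a Weyl chamber of $\Phi_0$ that meets $E^\tau$. Let $O_C$ be the orientation $\{\al+m\delta:\al<0\text{ on }C\}$. For a signed gallery $\gamma$ from $c$ to $d$, put
\[
\hat\gamma=[c_*,c]_{O_C}\,\gamma\,[d,c_*]_{O_C}\in G .
\]
This is multiplicative under concatenation. Call $\Psi\subset\Phi_0$ \emph{standard} if $\Psi=\{\al:\al(\xi)=0\}$ for some $\xi\in\overline C\cap E^\tau$. Let $G_\Psi$ be the group of all $\hat\gamma$ such that $\gamma$ follows $O_C$ at every wall that does not belong to $\wt\Psi$.

\begin{lemma}\label{lem:comm}
If $\Psi$ and $\Psi'$ are standard and orthogonal, then $G_\Psi$ and $G_{\Psi'}$ commute.
\end{lemma}

\begin{proof}
The union $\Psi\cup\Psi'$ is standard, defined by some $\xi$. The loops in question lie in the set of $y\in\cM$ such that $(\al+m\delta)(y)\notin-\mathrm i\,\R_{\ge0}$ whenever $\al(\xi)<0$. The translations $y\mapsto y-\mathrm it\xi$, for $t\ge0$, preserve this set. They move each loop into
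\[
\Omega=\{y\in\cM:\operatorname{Im}\al(y)>0\text{ whenever }\al(\xi)<0\}.
\]
Let $\cM_\Psi$ be the complement of the walls of $\wt\Psi$ in the quotient of $E^\tau\otimes\C$ by the common kernel of $\Psi$. The projection $\Omega\to\cM_\Psi\times\cM_{\Psi'}$ is onto and has convex fibres. So it is a homotopy equivalence.

A loop from $G_{\Psi'}$ follows $O_C$ at the walls of $\wt\Psi$. Its image in $\cM_\Psi$ is therefore null-homotopic, by the argument used for $\Omega_O$. The same holds with $\Psi$ and $\Psi'$ exchanged. So a commutator is null-homotopic in both factors, and hence in $\cM$.
\end{proof}

\subsection{Monotone chains}
Write $O\le_cO'$ if $O\cap\Phi^+(c)\subset O'$. For fixed $c$ this is a partial order. A \emph{chain} consists of symmetric orientations $O_0,\dots,O_m$ and alcoves $d_0,\dots,d_{m+1}$ such that $O_{t-1}\le_{d_t}O_t$ for $1\le t\le m$. Its \emph{value} is
\[
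\gamma=[d_0,d_1]_{O_0}\,[d_1,d_2]_{O_1}\cdots[d_m,d_{m+1}]_{O_m}\in G .
\]

Say that a pair $\pm\al\subset\Phi_0$ has \emph{type} $+$, $-$ or $0$ in $O$ according as it lies in $\Psi^+(O)$, in $\Psi^-(O)$, or in neither. Consider the roots of $O\cap\Phi^+(c)$ with linear part $\pm\al$.
\begin{itemize}
\item In type $+$ there are finitely many, and they all have the same linear part.
\item In type $0$ they are all the roots of $\Phi^+(c)$ with one of the two linear parts.
\item In type $-$ they are all but finitely many of the roots of $\Phi^+(c)$ with linear part $\pm\al$.
\end{itemize}
Hence along a chain the type can move only in the direction $+\to0\to-$. While the type is $0$, the set $Z_\al$ does not change.

\begin{prop}\label{prop:chain}
Let $\gamma$ be the value of a chain.
\begin{enumerate}
\item[(a)] If $O_m=\Phi^-(d_{m+1})$, or if $O_0=\Phi^+(d_0)$, then $\gamma\in G^+$.
\item[(b)] In all cases, $\gamma\in G^+\cS^{-1}G^+$.
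\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: chains without type $-$.} If $\Psi^-(O)=\emptyset$, then any finite set of alcoves has an upper bound for $\preceq_O$. In the notation of Lemma~\ref{lem:class}, take the alcove of $a+t\xi$ for large generic $t$.

We claim that if type $-$ does not occur in the chain, then
\[
\gamma\,[d_{m+1},d]_{O_m}\in G^+\quad\text{for some }d\succeq_{O_m}d_{m+1}.
\]
For $m=0$, take an upper bound of $d_0$ and $d_1$. For $m>0$, let $\gamma'$ be the product of the first $m$ factors. By induction there is $d'\succeq_{O_{m-1}}d_m$ with $\gamma'[d_m,d']_{O_{m-1}}\in G^+$. Since $O_{m-1}\le_{d_m}O_m$, we also have $d'\succeq_{O_m}d_m$. So $[d_m,d']_{O_{m-1}}=[d_m,d']_{O_m}$. Let $d$ be an upper bound of $d'$ and $d_{m+1}$ for $\preceq_{O_m}$. Then
\[
\gamma\,[d_{m+1},d]_{O_m}=\gamma'\,[d_m,d']_{O_m}\,[d',d]_{O_m}\in G^+,
\]
which proves the claim.

Reversing a chain and negating its orientations gives a chain whose value is the reversed word. Hence, if type $+$ does not occur, then $[d,d_0]_{O_0}\gamma\in G^+$ for some $d\preceq_{O_0}d_0$.

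If $O_m=\Phi^-(d_{m+1})$, then only type $+$ occurs, and $d\succeq_{O_m}d_{m+1}$ forces $d=d_{m+1}$. This and its reversal prove (a).

\smallskip
\emph{Step 2: removing jumps.} We turn to (b). Add $\Phi^-(d_0)$ at the start of the chain and $\Phi^+(d_{m+1})$ at the end, each with an empty gallery. This does not change the value. Now every pair starts with type $+$ and ends with type $-$. We insert further orientations with empty galleries, so that no pair passes directly from $+$ to $-$.

Let $O\le_cO'$ be consecutive. Consider the symmetric orientations $O''$ with
\[
O\le_cO''\le_cO',\qquad \Psi^-(O'')=\Psi^-(O).
\]
For a totally ordered family of these, take the union of the sets $O''\cap\Phi^+(c)$. It determines an orientation, since a failure of (O2) or (O3) involves only three roots. For a pair outside $\Psi^-(O)$, only one of its two linear parts occurs in the union, so its type is still not $-$. By Zorn's lemma there is a maximal $O''$.

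Suppose that some pair has type $+$ in $O''$ and type $-$ in $O'$. Put $\Psi=\Psi^+(O'')$. Let $a$ be the point that Lemma~\ref{lem:class} gives for $O''$, and let $\mathsf a$ be its alcove for $\wt\Psi$. By $(*)$, the orientations $O'$ and $O''$ differ on some wall of $\mathsf a$. So they differ on its whole $\tau$-orbit, which consists of mutually orthogonal walls of $\mathsf a$. Reflect $a$ in these walls. This gives a symmetric orientation with the same $\Psi^\pm$, which differs from $O''$ only on these walls and agrees with $O'$ there. That contradicts maximality. So inserting $O''$ removes the jumps between $O$ and $O'$.

\smallskip
\emph{Step 3: splitting the chain.} Let $\xi_t$ be a vector for $O_t$ as in Lemma~\ref{lem:class}. By monotonicity of types, no $\al\in\Phi_0$ is positive on one $\xi_t$ and negative on another. Choose a chamber $C$ that meets $E^\tau$ and has $\sum_t\xi_t$ in its closure. Then every $\xi_t$ lies in $\overline C$, and every $\Psi^\pm(O_t)$ is standard.

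Let $O_t^+$ agree with $O_t$ on the pairs of type $+$ and with $O_C$ on all other pairs. Define $O_t^-$ in the same way with type $-$. These are symmetric orientations by Lemma~\ref{lem:class}. On pairs of type $0$, $O_t$ already agrees with $O_C$.

Because there are no jumps, on each pair the orientations $O_{t-1}^+,O_t^+$ either agree with $O_{t-1},O_t$, or both agree with $O_C$. The same holds for $O_{t-1}^-,O_t^-$. So $(O_t^+)$ and $(O_t^-)$ are chains with the same alcoves $d_t$. Call their values $\gamma^+$ and $\gamma^-$. Note that $O_m^+=O_C=O_0^-$.

Use one underlying gallery for all three chains. Then $\hat\gamma$ is a product with one factor for each step. A step in the $t$-th segment contributes an element of $G_{\Psi^+(O_t)}$, an element of $G_{\Psi^-(O_t)}$, or $1$, according to the type of its wall. The factors of the first kind multiply to $\widehat{\gamma^+}$, and those of the second kind to $\widehat{\gamma^-}$. For $t\le t'$ we have
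\[
\Psi^-(O_t)\subset\Psi^-(O_{t'})\perp\Psi^+(O_{t'}).
\]
By Lemma~\ref{lem:comm}, each factor of the second kind commutes with all later factors of the first kind. Therefore $\hat\gamma=\widehat{\gamma^+}\,\widehat{\gamma^-}$, that is,
\[
\gamma=\gamma^+\,[d_{m+1},d_0]_{O_C}\,\gamma^- .
\]

By Step 1 there are alcoves $d^+$ and $d^-$ such that $\gamma^+[d_{m+1},d^+]_{O_C}$ and $[d^-,d_0]_{O_C}\gamma^-$ are positive. Replacing $d^+$ by an upper bound of $d^+$ and $d^-$, we may assume $d^-\preceq_{O_C}d^+$. Then
\[
\gamma=\bigl(\gamma^+[d_{m+1},d^+]_{O_C}\bigr)\,[d^-,d^+]_{O_C}^{-1}\,\bigl([d^-,d_0]_{O_C}\gamma^-\bigr)\in G^+\cS^{-1}G^+ .\qedhere
\]
\end{proof}

\section{Supports and the loop algebra}\label{sec:lie}

Let $\fg$ be the complex simple Lie algebra of type $\Phi_0$, with Cartan subalgebra $\fh$. The loop algebra $\fg[u^{\pm1}]$ is graded by the weights $\al+m\delta$ and $m\delta$. Its invariant form pairs opposite weight spaces perfectly. All subspaces below are graded. Let $E_\be$ be a root vector for $\be\in\Phi$.

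For any alcove $c$, let $\fn(c)$ and $\fn^-(c)$ be the sums of the weight spaces whose weights are positive, respectively negative, on $c$. The automorphism $\tau$ lifts to the loop algebra and preserves the form.

A \emph{polarization} is a subalgebra $\fb\supset\fh$ such that $\fb_{-\chi}$ is the annihilator of $\fb_\chi$ for every weight $\chi\ne0$. Examples are $\fh\oplus\fn(c)$ and $\fh\oplus\fn^-(c)$.

\begin{lemma}\label{lem:pol}
\leavevmode
\begin{enumerate}
\item[(a)] If $\fb$ is a polarization, then $O(\fb)=\{\be\in\Phi:E_\be\in\fb\}$ is an orientation.
\item[(b)] Let $\fb',\fb''$ be polarizations and let $c$ be an alcove. There is a unique polarization $\fb$, their \emph{join at $c$}, such that $\fb\cap\fn(c)$ is generated by $\fb'\cap\fn(c)$ and $\fb''\cap\fn(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Properties (O1) and (O2) are clear. If $k\in Z_\al$ and $k+1\notin Z_\al$, then $\fb$ contains $[E_{\al+k\delta},E_{-\al-(k+1)\delta}]$, and hence $\al^\vee u^{-1}$. Similarly, if $k'\notin Z_\al$ and $k'+1\in Z_\al$, then $\al^\vee u\in\fb$. These two elements are not orthogonal, so the two cases cannot both occur. This gives (O3).

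(b) Let $\fm$ be the subalgebra generated by the two intersections, and let $\fr$ be its annihilator in $\fn^-(c)$. We must show that $\fb=\fm\oplus\fh\oplus\fr$ is a subalgebra.

Let $y\in\fm$ and $r\in\fr$ be homogeneous. If $[y,r]$ has negative weight, it lies in $\fr$, because $([y,r],\fm)=(r,[\fm,y])=0$. If it has positive weight, it lies in $\fm$ exactly when $(y,[r,\fr])=0$. Hence $y$ normalizes $\fb$ if and only if $y\perp[\fr,\fr]$.

This condition holds for $y\in\fb'\cap\fn(c)$, since $\fr$ lies in the subalgebra $\fb'\cap\fn^-(c)$. It holds likewise for $y\in\fb''\cap\fn(c)$. The normalizer of $\fb$ is a subalgebra, so it contains $\fm$. Then $\fm\perp[\fr,\fr]$, so $[\fr,\fr]\subset\fr$.
\end{proof}

A \emph{state} is a pair $(c,L)$, where $c=wc_*$ is an alcove and $L\colon V_+\to V_c$ is linear with $L\cK\subset\cK$. A vector $\omega\in\cK$ is \emph{reached} if $L\kappa-\omega\in\cK$ for some $\kappa\in\cK$. A wall $H$ is \emph{live} if $e_H$ is reached. Since $\cK$ spans $V_+$, this is equivalent to $e_H^*L\ne0$.

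A nonzero homogeneous element of $\fn(c)$ is \emph{live} in either of two cases.
\begin{itemize}
\item It is a multiple of $E_\be$, and the wall of $\be$ is live.
\item It is a multiple of $\al^\vee u^m$, and $z^mh^2$ is reached for some $h\in B$ with this property: setting $q=1$ and $h_i=w\al_i$ turns $h$ into a root with linear part $\pm\al$.
\end{itemize}

\begin{lemma}\label{lem:bracket}
Let $c'$ be adjacent to $c$ across the wall with root $\al$ at $c$. Let $y\notin\C E_\al$ be live for $(c,L)$. Then for each $j\ge0$, the element $(\operatorname{ad}E_\al)^jy$ is zero or is live for $(c',\ph(c,c')L)$.
\end{lemma}

\begin{proof}
Let the step have type $i$. If $e_H$ or $z^mh^2$ is reached at $c$, then each term of its image in \eqref{eq:step} is reached at $c'$.

Let $y=E_\be$. The nonzero brackets have $j\le\max(0,-(\be,\al))$. They correspond exactly to the terms of \eqref{eq:step}. If $\be=m\delta-\al$ and $j=1$, take $h=h_i$.

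Now let $y$ have weight $m\delta$, with witness $h$. For $j=0$, $T_ih$ is a witness at $c'$, because $T_i$ becomes the reflection in $\al_i$ at $q=1$. If $[E_\al,y]\ne0$, then the Laurent polynomial $\ang{h_i,h}$ is nonzero at $q=1$. So it is nonzero at our transcendental $q$, and $\mu p_i^*(h^2)>0$. Hence the wall of $m\delta+\al$ is live. For $j\ge2$ the bracket vanishes.
\end{proof}

This lemma is the reason for the summands $z^mQ$ in $V$.

\begin{lemma}\label{lem:gen}
Suppose that every first wall of $(c,d)$ is live for $(c,L)$. Then $\fn(d)\cap\fn^-(c)$ is generated by the root vectors that are live for $(d,N(c,d)L)$.
\end{lemma}

\begin{proof}
These root vectors lie in $\fn(d)\cap\fn^-(c)$ by Lemma~\ref{lem:N}. Let $\fm$ be the subalgebra they generate. We use induction on $|\Sep(c,d)|$, the case $c=d$ being trivial.

Let $K$ be a last wall, with root $\al$ at $d$. By Lemmas \ref{lem:pos} and \ref{lem:last} it is live, so $E_\al\in\fm$. Put $d'=s_Kd$. Then $N(c,d')=\ph(d,d')N(c,d)$ by \eqref{eq:ext}.

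Every root $\be$ that is live at $d$ is negative on $c$, so $(\be,\al)\ne-2$. By \eqref{eq:step}, every root that is live for $(d',N(c,d')L)$ has the form $\be$ or $\be+\al$, with $\be$ live at $d$. So its root vector lies in $\fm$. By induction $\fm$ contains $\fn(d')\cap\fn^-(c)$. Together with $E_\al$, this spans $\fn(d)\cap\fn^-(c)$.
\end{proof}

\section{Faithfulness}\label{sec:proof}

Let $g\in\cP_k$. By \eqref{eq:lead} and Lemma~\ref{lem:N}, $x^k\rho[g]$ is polynomial in $x$, and
\[
\pi\,x^k\rho[g]\equiv L_k(g)\,\pi\pmod x .
\]
The map $L_k(g)$ depends only on $g$ and $k$. Any expression of $g$ as an element of $\cP_k$ writes it as a product of maps $\ph$ and $N$. So $(gc_*,L_k(g))$ is a state, by Lemma~\ref{lem:pos}.

Let $\tau$ act on $V$ by permuting the $e_\be$ and the $h_i$. It commutes with $\pi$ and conjugates $\rho_i$ to $\rho_{\tau i}$. Hence it commutes with $L_k(g)$, and the set of live walls is symmetric.

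\begin{prop}\label{prop:main}
Let $g\in\cP_k$.
\begin{enumerate}
\item[(a)] If the walls of $gc_*$ of type $J$ are not live for $L_k(g)$, then $g\sigma_J^{-1}\in\cP_k$.
\item[(b)] If $k\ge1$ and $L_k(g)=0$, then $g\in\cP_{k-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $k$. First we choose a positive word $p$, alcoves $d_0,d_1$, and a symmetric polarization $\fb_0$.

If $k=0$, take $p=g$, $d_0=d_1=c_*$ and $\fb_0=\fh\oplus\fn(c_*)$. The state at $d_1$ is the identity map, so every root vector of $\fn(c_*)$ is live.

If $k\ge1$, write $g=g's^{-1}p$, with $g'\in\cP_{k-1}$, $s\in\cS$ and $p\in G^+$, and with $s$ as short as possible. Put $d_0=g'c_*$, $d_1=g's^{-1}c_*$ and $\fb_0=\fh\oplus\fn^-(d_0)$. Every first wall of $(d_0,d_1)$ is live for $L_{k-1}(g')$. Otherwise, by symmetry and (a) for $k-1$, we could move a first letter of $s^{-1}$ into $g'$ and shorten $s$. So Lemma~\ref{lem:gen} applies.

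In both cases, $\fb_0\cap\fn(d_1)$ is generated by elements that are live at $d_1$.

Write $p=\sigma_{J_1}\cdots\sigma_{J_m}$. Let $d_1,\dots,d_{m+1}$ be the symmetric alcoves that $p$ visits. Each carries the state $L_k$ of the corresponding prefix of $g$. For $1\le t\le m$, let $\fb_t$ be the join at $d_t$ of $\fb_{t-1}$ and $\fh\oplus\fn^-(d_{t+1})$. It is symmetric.

\smallskip
\emph{Claim: $\fb_t\cap\fn(d_{t+1})$ is generated by elements that are live at $d_{t+1}$.}

Let $Y$ be a set of live generators of $\fb_{t-1}\cap\fn(d_t)$. The algebra $\fa=\fn(d_t)\cap\fn^-(d_{t+1})$ is abelian. It is spanned by the root vectors of the walls crossed by $\sigma_{J_t}$. Let $\fm$ be generated by the iterated brackets
\[
[a_1,[a_2,\dots,[a_j,y]\dots]],\qquad j\ge0,\quad y\in Y\setminus\fa,
\]
where the $a_l$ are root vectors in $\fa$. Then $\fa$ normalizes $\fm$, and $\fm\subset\fn(d_t)\cap\fn(d_{t+1})$. So $\fb_t\cap\fn(d_t)=\fa\oplus\fm$. Since $\fb_t$ contains no root vector opposite to one in $\fa$, we get $\fb_t\cap\fn(d_{t+1})=\fm$. The $a_l$ commute, so we may apply Lemma~\ref{lem:bracket} once for each wall of the orbit. It shows that the nonzero generators of $\fm$ are live. This proves the claim.

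\smallskip
Put $O_t=O(\fb_t)$. With the alcoves $d_t$, these orientations form a chain. For $t\ge1$ we have $\fa\subset\fb_t$, so $[d_t,d_{t+1}]_{O_t}=\sigma_{J_t}$. The value of the chain is therefore $p$ if $k=0$, and $s^{-1}p$ if $k\ge1$.

A simple root of $d_{m+1}=gc_*$ is not a sum of two weights of $\fn(d_{m+1})$. So the claim gives:
\begin{equation}\label{eq:simple}
\text{if a simple root of }d_{m+1}\text{ lies in }O_m,\text{ then its wall is live.}
\end{equation}

(a) By \eqref{eq:simple}, the simple roots of type $J$ are not in $O_m$. So the step from $d_{m+1}$ across their walls follows $O_m$ when it has negative sign. Replace $d_{m+1}$ by the end of this step. The new chain has value $p\sigma_J^{-1}$ if $k=0$, and $s^{-1}p\sigma_J^{-1}$ if $k\ge1$.

If $k=0$, then $O_0=\Phi^+(d_0)$, and Proposition~\ref{prop:chain}(a) gives $g\sigma_J^{-1}\in G^+$. If $k\ge1$, then Proposition~\ref{prop:chain}(b) gives
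\[
g\sigma_J^{-1}\in\cP_{k-1}\,G^+\cS^{-1}G^+=\cP_k .
\]

(b) No wall is live. By \eqref{eq:simple} and $(*)$, $O_m=\Phi^-(d_{m+1})$. By Proposition~\ref{prop:chain}(a), $s^{-1}p\in G^+$. So $g\in\cP_{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We have seen that $x^k\rho[g]$ is polynomial for $g\in\cP_k$. Conversely, suppose that $x^k\rho[g]$ is polynomial, and let $l$ be minimal with $g\in\cP_l$. If $l>k$, then $L_l(g)=0$. This contradicts Proposition~\ref{prop:main}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $g$ be the reversal of an element in the kernel of $G\to A\to\GL_D(R)$. Then $\rho[g]=\rho[g^{-1}]=1$. By Theorem~\ref{C}, both $g$ and $g^{-1}$ are positive. Their exponent sums are therefore $0$, so $g=1$.

The group $\Z\times F_2$ is bi-orderable. By the theorem of Mal'cev and Neumann \cite{Neu}, its group ring $R$ embeds in a division ring.
\end{proof}

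\section{Residual properties}

\begin{proof}[Proof of Theorem \ref{B}]
Here $q$ is again an indeterminate. Let $I$ be the augmentation ideal of $R_{\mathbb Q}=R\otimes\mathbb Q$. The Magnus map
\[
q\mapsto1+t_0,\qquad z\mapsto1+t_1,\qquad X\mapsto1+t_2
\]
embeds $R_{\mathbb Q}$ in the ring of power series in a central variable $t_0$ and non-commuting variables $t_1,t_2$ (see \cite{Fox}). Hence $\bigcap_mI^m=0$.

Modulo $I$ we have $\ep=\mu=\nu=0$. By \eqref{eq:S} and \eqref{eq:rho}, the representation becomes the natural action of $W$ on
\[
\mathbb Q^{\Phi_0}\oplus\Sym^2\bigl(\mathbb Q\Phi_0\oplus\mathbb Q\delta\bigr).
\]
An element of $G_1$ acts on $E^\tau$ by a translation. Since $E^\tau$ meets an open Weyl chamber, it also acts on $E$ by a translation. So it acts trivially on the first summand, fixes $\delta$, and changes each root by a multiple of $\delta$. Filter the second summand by powers of $\delta$. In a basis adapted to this filtration, all elements of $\rho(G_1)$ are upper unitriangular modulo $I$.

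Let $\mathcal J\subset M_D(R_{\mathbb Q})$ be the algebra of matrices that are strictly upper triangular modulo $I$. Then $\rho(G_1)\subset1+\mathcal J$, and $\mathcal J^{Dm}\subset M_D(I^m)$. So the image $\mathcal J_m$ of $\mathcal J$ in $M_D(R_{\mathbb Q}/I^m)$ is a nilpotent $\mathbb Q$-algebra, and $1+\mathcal J_m$ is a torsion-free nilpotent group. By Theorem~\ref{A}, each nontrivial element of $G_1$ survives in $1+\mathcal J_m$ for some $m$.

Thus $G_1$ is residually torsion-free nilpotent, and therefore bi-orderable. It has finite index in $G$, so it is finitely generated. Finitely generated torsion-free nilpotent groups are residually finite $p$-groups for every prime $p$ \cite{Gru}, so the same holds for $G_1$. Finally, a group with a residually finite subgroup of finite index is residually finite.
\end{proof}

\end{document}
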